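\documentclass[12pt,a4paper]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}

\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\RN}{\mathbb{R}^{2n}}
\newcommand{\eps}{\varepsilon}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\Id}{\mathrm{Id}}
\newcommand{\cl}{\mathrm{cl}}

\theoremstyle{plain}
\newtheorem{theo}{Theorem}[subsection]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lemma}[theo]{Lemma}
\newtheorem{corol}[theo]{Corollary}
\newtheorem{question}[theo]{Question}
\theoremstyle{definition}
\newtheorem{definition}[theo]{Definition}
\newtheorem{remark}[theo]{Remark}
\newtheorem{example}[theo]{Example}

\title{Symplectic rigidity for piecewise linear and piecewise smooth homeomorphisms}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
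We prove that, in every dimension, a piecewise linear, piecewise smooth or subanalytic bilipschitz symplectic embedding of a convex domain is a $C^0$-limit of Hamiltonian diffeomorphisms. Gromov's non-squeezing theorem therefore holds for these maps. We also prove the Arnold conjecture for Hamiltonian isotopies of the same regularity on closed aspherical manifolds.

Following Humili\`ere, we conjugate the map by the Liouville flow. We then approximate the resulting discontinuous Hamiltonian vector field by smooth ones, all of whose orbits stay close to the true orbits.
\end{abstract}

\section{Introduction}

\subsection{Two notions of symplectic map}

Let $\omega$ be the standard symplectic form on $\RN$. A map which is not differentiable can be called symplectic for two different reasons. It may be a $C^0$-limit of smooth symplectic maps. It then inherits their rigidity, starting with Gromov's non-squeezing theorem \cite{gromov}. Or it may have enough derivatives for the equation $\phi^*\omega=\omega$ to make sense, and satisfy it.

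In this paper, an \emph{embedding} of an open set $U\subset\RN$ is an injective and locally bilipschitz map $\phi:U\to\RN$. We call it \emph{symplectic} if $d\phi(x)$ is a symplectic matrix for almost every $x$. The simplest examples are the \emph{piecewise linear} ones: continuous injective maps which are affine and symplectic on each simplex of a locally finite triangulation.

An embedding which is symplectic in the first sense is symplectic in the second. In the other direction, Humili\`ere \cite{humi} studied the group $G_1$ of compactly supported symplectic homeomorphisms with zero flux that are connected to the identity in the bilipschitz topology. He related them to smooth Hamiltonian dynamics by writing them as products of maps Lipschitz-close to the identity, which have generating functions. That argument gives no information about a map with a sharp corner unless such a factorization is known.

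\subsection{Question and results}

\begin{question}\label{question}
Which symplectic embeddings are $C^0$-limits of smooth ones? In particular, can a piecewise linear symplectic embedding squeeze a ball into a thinner cylinder?
\end{question}

To our knowledge the second question was open. Its answer is not evident, because a single corner can destroy symplectic rigidity: for $n\geq3$, Eliashberg and Murphy \cite{caps} constructed closed exact Lagrangian submanifolds of $\RN$ which are smooth except at one conical point.

In Section \ref{section tame} we define a class of Lipschitz maps, called \emph{tame}, which look like cones near each point. It contains the piecewise linear maps, the piecewise $C^1$ maps and the locally Lipschitz subanalytic maps. It is stable under composition and inversion.

\begin{theo}\label{theo embedding}
Let $U\subset\RN$ be a convex open set and let $\phi:U\to\RN$ be a tame symplectic embedding. Then $\phi$ is the limit, uniformly on compact subsets of $U$, of a sequence of smooth compactly supported Hamiltonian diffeomorphisms of $\RN$.
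\end{theo}

\begin{corol}\label{corol squeezing}
Let $K\subset\RN$ be compact and convex, and let $W\subset\RN$ be open. If some neighbourhood of $K$ has a symplectic embedding into $W$ which is smooth, or piecewise linear, or tame, then there are such embeddings of all three kinds.

In particular, if the open ball $B^{2n}(r)$ has a tame symplectic embedding into $B^2(R)\times\R^{2n-2}$, then $r\leq R$.
\end{corol}

By Theorem \ref{theo embedding}, the Eliashberg--Gromov theorem \cite{eliashberg} also extends: a diffeomorphism which is a $C^0$-limit of tame symplectic embeddings is symplectic.

Our second theorem concerns isotopies of an arbitrary connected symplectic manifold $(M,\omega)$. A \emph{tame Hamiltonian isotopy} is a compactly supported, tame, bilipschitz symplectic isotopy which solves Hamilton's equation almost everywhere for a tame Lipschitz function $H$ (Definition \ref{def isotopy}). Its vector field is in general discontinuous.

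\begin{theo}\label{theo isotopy}
Let $(\phi_t)_{t\in[0,1]}$ be a tame Hamiltonian isotopy generated by $H$. There are smooth Hamiltonians $G_j$, supported in a fixed compact set and with uniformly bounded vector fields, such that $G_j\to H$ and $\phi_{G_j}^t\to\phi_t$ uniformly on $[0,1]\times M$.
\end{theo}

Thus $(\phi_t)$ is a $C^0$-Hamiltonian isotopy in the sense of M\"uller and Oh \cite{muller-oh}. The time one maps of $C^0$-Hamiltonian isotopies are called \emph{hameomorphisms}. In dimension at least four they violate the Arnold conjecture \cite{bhs1}, but the tame ones do not. Write $\cl(M)-1$ for the maximal length of a non-zero product of real cohomology classes of positive degree.

\begin{corol}\label{corol arnold}
Assume that $M$ is closed and that $\omega$ and $c_1$ vanish on $\pi_2(M)$. The time one map of a tame Hamiltonian isotopy has at least $\cl(M)$ fixed points. On the torus $\mathbb T^{2n}$ it has at least $2n+1$.
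\end{corol}

Finally, let $\mu_t(x)=e^{t/2}x$ be the Liouville flow of $\RN$. Humili\`ere extended the Calabi homomorphism to a group $G_3$. Its elements are the homeomorphisms $\phi$ which are $C^0$-limits of symplectic diffeomorphisms supported in a fixed compact set, and for which $[\mu_t,\phi]=\mu_t\phi\mu_t^{-1}\phi^{-1}$ is a $C^0$-Hamiltonian isotopy for small $t\geq0$.

\begin{corol}\label{corol calabi}
The group of compactly supported tame bilipschitz symplectic homeomorphisms of $\RN$ is contained in the group of hameomorphisms and in $G_3$.
\end{corol}

\begin{remark}
We do not answer Question \ref{question} for all bilipschitz maps. The conical structure is used in an essential way in Section \ref{section conical}.
\end{remark}

\subsection{Motivation}

The paper \cite{humi} pursued two aims. One was to extend the Calabi homomorphism far enough to show that the group of area preserving homeomorphisms of the disk is not simple. Non-simplicity and the extension have both been established since \cite{chs,chmss1,chmss2}. The other was to find out how much of Hamiltonian dynamics survives for non-smooth maps, with bilipschitz maps as a natural test. Our results belong to this second programme, and they are new in dimension at least four.

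They also bear on piecewise linear symplectic geometry. The results we know in that subject go from smooth objects to piecewise linear ones: see Gratza \cite{gratza} for maps, Bertelson and Distexhe \cite{bd} for manifolds, and Rollin \cite{rollin} for isotropic tori. Theorem \ref{theo embedding} goes the opposite way, which is the direction needed to transfer rigidity.

One could try to smooth a piecewise linear map face by face. At a vertex, one would then have to connect a contactomorphism of $S^{2n-1}$ to the identity, and no general way of doing so is known. We avoid this problem. As in the extension after restriction principle \cite{eh}, and as in \cite{humi}, we conjugate the map by dilations and get an isotopy with a Lipschitz Hamiltonian. Mollifying this Hamiltonian is not enough, because orbits can be trapped near its singularities (Example \ref{example trap}). Two constructions overcome this.
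\begin{itemize}
\item We glue local approximations along hypersurfaces of space-time that every orbit crosses quickly. The approximations then need not be compatible in any way (Section \ref{section gluing}).
\item From time to time we translate the Hamiltonian slightly, in a direction which releases the trapped orbits for good (Section \ref{section conical}).
\end{itemize}
They are combined by an induction on tangent cones, modelled on Federer's dimension reduction \cite{federer}.

\section{Tame maps and tame systems}

\subsection{Tame maps}\label{section tame}

A \emph{modulus} is a continuous concave function $\varpi:[0,\infty)\to[0,\infty)$ which vanishes exactly at $0$. It is non-decreasing, it satisfies $\varpi(Cr)\leq C\varpi(r)$ for $C\geq1$, and $r=O(\varpi(r))$ as $r\to0$.

\begin{definition}
Let $f$ be a locally Lipschitz map from an open subset of $\R^p$ to $\R^q$. We say that $f$ \emph{has tangent maps} if there is a modulus $\varpi$ such that, at every point $z$,
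\begin{equation}\label{eq tangent}
f(z+h)=f(z)+f_z(h)+O\big(|h|\,\varpi(|h|)\big)\qquad\text{as }h\to0,
\end{equation}
for some map $f_z:\R^p\to\R^q$ which is positively homogeneous of degree one. The implied constant, and the range of $h$ where the estimate holds, may depend on $z$. The map $f$ is \emph{tame} if it has tangent maps, each $f_z$ has tangent maps, each of those has tangent maps, and so on indefinitely.
\end{definition}

Apart from the rate in (\ref{eq tangent}), this is Nesterov's notion of lexicographic smoothness \cite{nesterov}. The map $f_z$ is the locally uniform limit of $h\mapsto(f(z+rh)-f(z))/r$ as $r\to0^+$, so it is Lipschitz. Countably many moduli $\varpi_k$ are all $O(\varpi)$ near $0$ for the single modulus $\varpi=\sum2^{-k}\min(1,\varpi_k)$. Hence tameness is a local property.

We call a continuous map $f$ \emph{piecewise $C^1$} if every point has a neighbourhood on which there are $C^1$ maps $f^1,\dots,f^m$ with $f(z)\in\{f^1(z),\dots,f^m(z)\}$ for all $z$. Piecewise linear maps are piecewise $C^1$.

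\begin{lemma}\label{lemma tame}
A locally Lipschitz map which is piecewise $C^1$ or subanalytic is tame. If $f$ and $g$ are tame, so are $(f,g)$ and $g\circ f$, when defined. The inverse of a tame, injective and locally bilipschitz map between open subsets of $\R^p$ is tame.
\end{lemma}

\begin{proof}
Let $f$ be piecewise $C^1$. Working locally, we may assume that the $df^i$ have a common modulus of continuity $\varpi$. Fix $z$ and discard the $f^i$ with $f^i(z)\neq f(z)$. Let $|h|=1$ and let $r$ be small. As $s$ varies in $(0,r]$, the point $(f(z+sh)-f(z))/s$ moves continuously in the union of the closed balls of radius $\varpi(r)$ centred at the points $df^i(z)h$. A connected subset of this union has diameter at most $2m\varpi(r)$. So the limit $f_z(h)$ exists and (\ref{eq tangent}) holds. Moreover $f_z(h)$ is one of the $df^i(z)h$, so $f_z$ is again piecewise $C^1$.

A continuous subanalytic map is locally definable in the structure $\R_{\mathrm{an}}$. A bounded definable function of $s>0$ has a limit at $0$, and differs from it by $O(s^{1/k})$ for some $k$ \cite{vdm}. So $f_z(h)$ exists for each $h$, and $f_z$ is definable. The convergence is uniform for $|h|\leq1$ since $f$ is Lipschitz near $z$. The uniform error is a definable function of $s$, hence is $O(s^{1/k})$ for some $k$. One modulus dominates all these powers, and the argument applies again to $f_z$.

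The last assertions follow from the formulas $(f,g)_z=(f_z,g_z)$, $(g\circ f)_z=g_{f(z)}\circ f_z$ and $(f^{-1})_{f(z)}=(f_z)^{-1}$. The error terms are controlled by the Lipschitz constants and the sum of the moduli. In the last formula $f_z$ is onto, because it is bilipschitz and so its image is both closed and open.
\end{proof}

In particular, tameness makes sense for maps between smooth manifolds.

\subsection{Lipschitz Hamiltonian systems}

Equip $(M,\omega)$, of dimension $2n$, with a compatible Riemannian metric and its distance $d$. On $\RN$ we use the Euclidean metric. For a function $G$ on an open subset of $\R\times M$, set $G_t=G(t,\cdot)$ and define $X_G$ by $\iota_{X_G}\omega=dG_t$. Then $|X_G|=|dG_t|$.

It is convenient to describe an isotopy $(\phi_t)$ by the map $Y(t,x)=\phi_t^{-1}(x)$, which is constant along its orbits.

\begin{definition}
A \emph{system} on an open set $\OO\subset\R\times M$ is a pair of locally Lipschitz maps $Y:\OO\to M$ and $H:\OO\to\R$ such that $(t,x)\mapsto(t,Y(t,x))$ is injective and locally bilipschitz, and
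\begin{equation}\label{eq system}
Y^*\omega=\omega+dH\wedge dt\qquad\text{almost everywhere.}
\end{equation}
It is \emph{tame} if $Y$ and $H$ are tame. It is \emph{conical} if $\OO=\R\times\RN$ and $Y$, $H$ are positively homogeneous of degree one.
\end{definition}

The kernel of the right hand side of (\ref{eq system}) is spanned by $\partial_t+X_H$. So (\ref{eq system}) says exactly that, almost everywhere, the differential of $Y(t,\cdot)$ is symplectic and $dY(\partial_t+X_H)=0$. The second condition is Hamilton's equation. For a conical system, $H$ is globally Lipschitz and $(t,x)\mapsto(t,Y(t,x))$ is a bilipschitz homeomorphism of $\R\times\RN$.

\begin{definition}\label{def isotopy}
Let $(\phi_t)_{t\in[0,1]}$ be a path of homeomorphisms of $M$ supported in a fixed compact set, with $\phi_0=\Id$, such that $(t,x)\mapsto(t,\phi_t(x))$ is bilipschitz. Let $H$ be a compactly supported Lipschitz function on $[0,1]\times M$. We say that $(\phi_t)$ is a \emph{tame Hamiltonian isotopy generated by $H$} if $Y(t,x)=\phi_t^{-1}(x)$ and $H$ form a tame system on $(0,1)\times M$.
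\end{definition}

Let $(Y,H)$ be a tame system with $|dH_t|\leq\Lambda_H$ almost everywhere, and let $z=(t,x)\in\OO$. Choose a Darboux chart at $x$ whose differential at $x$ is an isometry, and any Darboux chart at $Y(z)$. On $\RN$ we take the identity charts. The pair $(Y_z,H_z)$ computed in these charts is the \emph{tangent system} at $z$.

\begin{lemma}\label{lemma tangent}
The tangent system is a tame conical system, and it satisfies the same bound $|d(H_z)_t|\leq\Lambda_H$.
\end{lemma}

\begin{proof}
The rescaled maps $(Y(z+rh)-Y(z))/r$ and $(H(z+rh)-H(z))/r$ satisfy (\ref{eq system}). They converge locally uniformly to $Y_z$ and $H_z$, and their differentials converge weakly-$*$ in $L^\infty_{\mathrm{loc}}$. In coordinates $Y^*\omega=\sum_id(Y^i\,dY^{n+i})$, so (\ref{eq system}) passes to the limit in the sense of distributions. The Lipschitz and bilipschitz bounds also pass to the limit.
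\end{proof}

An \emph{orbit of $G$ in $A\subset\R\times M$} is a curve $t\mapsto(t,x(t))\in A$, defined on an interval, with $\dot x=X_G(t,x)$. We say that $Y$ \emph{varies by at most $\eps$} along a curve if the image of the curve under $Y$ has diameter at most $\eps$.

\begin{definition}
A smooth function $G$, defined near $A\subset\OO$, is an \emph{$(\eps,\Lambda)$-approximation} of $(Y,H)$ on $A$ if
\begin{itemize}
\item $|G-H|\leq\eps$ and $|dG_t|\leq\Lambda$ on $A$,
\item $Y$ varies by at most $\eps$ along every orbit of $G$ in $A$.
\end{itemize}
The system is \emph{$\Lambda$-approximable} if such a function exists for every $\eps>0$ and every compact $A\subset\OO$.
\end{definition}

Both theorems will follow from the next statement, proved in Section \ref{section proof}.

\begin{prop}\label{prop main}
A tame system with $|dH_t|\leq\Lambda_H$ is $(\Lambda_H+4n+5)$-approximable. The approximations can be chosen to vanish at all points whose distance to the support of $H$ exceeds $\eps$.
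\end{prop}

\subsection{The system attached to an embedding}

Let $Z(x)=x/2$ be the Liouville vector field of $\RN$ and let $\lambda=\iota_Z\omega$. Let $\phi$ be a tame symplectic embedding of a convex open set $U$. The locally bounded one-form $\lambda-(\phi^{-1})^*\lambda$ is closed in the sense of distributions, and $\phi(U)$ is simply connected. Hence there is a locally Lipschitz function $S$ on $\phi(U)$ with
\begin{equation}\label{eq action}
dS=\lambda-(\phi^{-1})^*\lambda .
\end{equation}
For $s>0$, set $\phi_s(y)=s\,\phi(y/s)$. This is $\mu_t\phi\mu_t^{-1}$ for $s=e^{t/2}$. We use $s$ as the time variable.

\begin{lemma}\label{lemma liouville}
The maps $Y(s,x)=s\,\phi^{-1}(x/s)$ and $H(s,x)=2s\,S(x/s)$ form a tame system on $\{(s,x)\mid s>0,\ x/s\in\phi(U)\}$.
\end{lemma}

\begin{proof}
Each $\phi_s$ is symplectic. Almost everywhere, the velocity of the isotopy $(\phi_s)$ at the point $x$ is $2(Z-\phi_*Z)(x/s)$. Its interior product with $\omega$ is $2\,dS(x/s)=dH_s(x)$. This gives (\ref{eq system}).

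By Lemma \ref{lemma tame}, it remains to check that $S$ is tame. Fix $x$, let $y=\phi^{-1}(x)$, and regard $\lambda_x$ and $\lambda_y$ as linear functions on $\RN$. By (\ref{eq action}), the differential of $S-\lambda_x+\lambda_y\circ\phi^{-1}$ at $x+h$ is $O(|h|)$. Therefore
$$S(x+h)-S(x)=\lambda_x(h)-\lambda_y\big(\phi^{-1}(x+h)-y\big)+O(|h|^2).$$
So $S$ has tangent maps, with the modulus of $\phi^{-1}$. They are the maps $\lambda_x-\lambda_y\circ(\phi^{-1})_x$, which are tame.
\end{proof}

\section{Proof of the main theorems}\label{section proof}

\subsection{Gluing local approximations}\label{section gluing}

\begin{lemma}\label{lemma gluing}
Let $(Y,H)$ be a tame system on $\OO$ with $|dH_t|\leq\Lambda_H$, let $E\subset A\subset\OO$ be compact sets, and let $\Lambda\geq\Lambda_H+1$. Assume that the tangent system at every point of $E$ is $\Lambda$-approximable. Then, for every $\eps>0$, there is a smooth function $G$ near $A$ such that
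\begin{itemize}
\item $|G-H|\leq\eps$ and $|dG_t|\leq\Lambda+2$ on $A$,
\item $Y$ varies by at most $\eps$ along every orbit of $G$ in $E$,
\item $G$ vanishes at distance more than $\eps$ from the support of $H$.
\end{itemize}
\end{lemma}

\begin{proof}
Set $\kappa=1/(2\Lambda+4)$. We denote by $B(z,r)$ the open balls of $\R\times M$ for the distance
$$\delta\big((t,x),(t',x')\big)=|t-t'|+\kappa\,d(x,x').$$
These balls are so flat that orbits cannot follow their boundaries. Indeed, let $\gamma(t)=(t,x(t))$ be a curve with $|\dot x|\leq\Lambda+2$, and let $z=(t_0,x_0)$. Then $\delta(\gamma(t),z)$ is the maximum of the two functions $\pm(t-t_0)+\kappa\,d(x(t),x_0)$. One increases and the other decreases, both at rate at least $1/2$. Consequently:
\begin{quote}
$(*)$ The times at which $\gamma$ lies in a given ball form an interval, and $\gamma$ spends time at most $4(r-r')$ in $B(z,r)\setminus B(z,r')$.
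\end{quote}

Fix a compact neighbourhood $A^+\subset\OO$ of $A$. Let $L$ be a Lipschitz constant of $Y$ on $A^+$ for $\delta$, and let $T$ be the length of an interval containing the times of all points of $A$. There is a number $N$ such that, for all small $r$, a ball of radius $3r$ contains at most $N$ points of any $r/2$-separated subset of $A$.

\medskip
\emph{Step 1: local approximations.} Let $\varpi$ be a modulus for both $Y$ and $H$. Let $z\in E$, and work in the charts that define the tangent system. For small $r$, the ball $B(z,r)$ lies in $\{z+h\mid|h|\leq2r/\kappa\}$. Take an $(r\varpi(r),\Lambda)$-approximation $F$ of $(Y_z,H_z)$ on $\{|h|\leq2r/\kappa\}$, and consider the function $z+h\mapsto H(z)+F(h)$. Its orbits are translates of those of $F$. By (\ref{eq tangent}), it differs from $H$ by $O(r\varpi(r))$, and $Y$ varies by $O(r\varpi(r))$ along its orbits. Hence, for every $r$ below a bound depending on $z$, the system $(Y,H)$ has an $(r\sqrt{\varpi(r)},\Lambda+1)$-approximation on $B(z,r)$.

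\medskip
\emph{Step 2: the covering.} Let $\theta\in(0,1/2)$ be small, and set $\theta_k=2^{-k}\theta$ for $k\geq1$. Choose radii $r_k$ decreasing to $0$, with $\sqrt{\varpi(r_k)}\leq\theta_k^2$. We take $r_1\leq\theta$ so small that the bound $N$ applies, and that the balls of radius $2r_1$ centred in $A$ lie in $A^+$.

Let $E_k$ be the set of $z\in E$ for which there is an $(r_k\theta_k^2,\Lambda+1)$-approximation on $B(z,r_k)$. By Step 1, the $E_k$ cover $E$. Choose a maximal $r_k/2$-separated subset $Z_k$ of $E_k$. The balls $B(z,r_k/2)$, for $z\in Z_k$ and $k\geq1$, cover $E$. By compactness, those with $k\leq m$ suffice, for some $m$.

List the balls $B(z,r_k)$, for $z\in Z_k$ and $k\leq m$, as $B_1,\dots,B_p$, \emph{in order of non-decreasing radius}. If $B_i$ has radius $r_k$, we say that it has \emph{rank} $k$, and we attach to it:
\begin{itemize}
\item an $(r_k\theta_k^2,\Lambda+1)$-approximation $F^i$ on $B_i$,
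\item the concentric ball $B_i'$ of radius $(1-\theta_k)r_k$,
\item a smooth function $\chi^i$ with values in $[0,1]$, compactly supported in $B_i$, equal to $1$ on $B_i'$, and with $|d\chi^i_t|\leq1/(\theta_kr_k)$.
\end{itemize}
Such a $\chi^i$ exists because $\kappa\leq1/4$. If $H$ vanishes on $B_i$, then $\partial_tY=0$ there, and we take $F^i=0$.

\medskip
\emph{Step 3: the function $G$.} By mollification and a partition of unity, choose a smooth function $G^0$ on $A^+$ with $|G^0-H|\leq r_m\theta_m^2$ and $|dG^0_t|\leq\Lambda$, which vanishes at distance more than $\theta$ from the support of $H$. Define
$$G^i=(1-\chi^i)\,G^{i-1}+\chi^iF^i,\qquad G=G^p .$$
Let $B_i$ have rank $k$. Since the radii do not decrease, induction gives $|G^{i-1}-H|\leq r_k\theta_k^2$ and $|G^i-H|\leq r_k\theta_k^2$. Hence $|(F^i-G^{i-1})\,d\chi^i_t|\leq2\theta_k$, and on $B_i$ we get
$$|dG^i_t|\leq\max\big(|dG^{i-1}_t|,\Lambda+1\big)+2\theta_k .$$
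A point lies in at most $N$ balls of each rank, so $|dG_t|\leq\Lambda+1+2N\theta$. For small $\theta$, the first and third conclusions of the lemma hold.

\medskip
\emph{Step 4: the orbits of $G$.} Let $\gamma$ be an orbit of $G$ in $E$. It satisfies $(*)$, and it is $\frac32$-Lipschitz for $\delta$. Cutting it into pieces of duration at most $r_k$, we see that it meets at most $N(T+1)/r_k$ balls of rank $k$.

For each time $t$, let $i(t)$ be the largest index $i$ such that $\gamma(t)\in B_i$. Fix a ball $B_i$ of rank $k$. The later balls have rank at most $k$, and at most $kN$ of them meet $B_i$. By $(*)$, the set
$$\{t\mid i(t)=i,\ \gamma(t)\in B_i'\}$$
is a union of at most $kN+1$ intervals. Near the corresponding points of $\gamma$ we have $G=F^i$. So $Y$ varies by at most $r_k\theta_k^2$ on each of these intervals. The other times with $i(t)=i$ form finitely many intervals of total length at most $4\theta_kr_k$, again by $(*)$. The variations of $Y$ on these add up to at most $6L\theta_kr_k$.

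All these intervals together partition the domain of $\gamma$. Thus $Y$ varies along $\gamma$ by at most
$$\sum_{k\geq1}\frac{N(T+1)}{r_k}\Big((kN+1)\,r_k\theta_k^2+6L\,\theta_kr_k\Big)\leq C\theta ,$$
where $C$ depends only on $N$, $T$ and $L$. It remains to take $\theta\leq\eps/C$.
\end{proof}

\subsection{Conical systems}\label{section conical}

The \emph{spine} of a conical system $(Y,H)$ is the set
$$V=\{u\in\R\times\RN\mid Y(z+u)=Y(z)+Y(u)\text{ for all }z\}.$$
It is an additive subgroup invariant under positive dilations, hence a linear subspace.

If the system is tame, the spine of the tangent system at $z$ contains $V+\R z$. Indeed, $Y_z(h+u)=Y_z(h)+Y(u)$ for $u\in V$. Moreover, the identity
$$Y\big(z+r(h+z)\big)=(1+r)\,Y\Big(z+\frac r{1+r}\,h\Big)$$
gives $Y_z(h+z)=Y_z(h)+Y(z)$. Taking $h=0$ shows that $Y_z(u)=Y(u)$ and $Y_z(z)=Y(z)$, which proves the assertion.

\begin{prop}\label{prop conical}
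Let $(Y,H)$ be a tame conical system with $|dH_t|\leq\Lambda_H$, whose spine $V$ has codimension at most $m$. Then it is $(\Lambda_H+2m+1)$-approximable.
\end{prop}

\begin{proof}
Since $Y(1,\cdot)$ is a homeomorphism of $\RN$, there is a unique point $a=(1,a')$ with $Y(a)=0$. The ray through $a$ is the forward orbit of the origin.

Suppose first that $a\in V$. Then $Y$ is invariant under translation along $a$, so $a$ lies in the kernel of $Y^*\omega$. By (\ref{eq system}), $X_H=a'$ almost everywhere, and $H(t,x)=\omega(a',x)+c(t)$ for a continuous function $c$. Replace $c$ by a smooth approximation. The resulting Hamiltonian has the vector field $a'$, and $Y$ is constant along its orbits. This settles the case $a\in V$, and in particular the case $m=0$.

We now assume that $a\notin V$, and argue by induction on $m$. Set $\Lambda=\Lambda_H+2m+1$. Let $A$ be compact, and let $A^+$ be its closed $1$-neighbourhood. At a point outside $V$, the spine of the tangent system has codimension at most $m-1$. By Lemma \ref{lemma tangent} and the induction hypothesis, that system is $(\Lambda-2)$-approximable. Apply Lemma \ref{lemma gluing} to the sets
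$$\{z\in A^+\mid\mathrm{dist}(z,V)\geq1/j\}\subset A^+,$$
with $\eps=1/j$. We obtain smooth functions $G_j$ which converge to $H$ uniformly on $A^+$, whose vector fields are bounded by $\Lambda$ on $A^+$, and which have the following property.
\begin{quote}
$(**)$ If a curve $z(t)$ is a uniform limit of orbits of $G_j$ in $A^+$, with $j\to\infty$, then $Y(z(t))$ is locally constant on $\{t\mid z(t)\notin V\}$.
\end{quote}

If $V\subset\{t=0\}$, then $Y$ is constant along every such limit curve, by continuity. By the Arzel\`a--Ascoli theorem, $G_j$ is then an $(\eps,\Lambda)$-approximation on $A$ for all large $j$, and we are done.

Otherwise a limit curve may stay in $V$ for a long time, and we have to release it. Choose $w\in V$ with time component $1$, and set $e=a-w$. This vector has time component $0$, and we also regard it as a vector of $\RN$. Consider the closed half-space
$$\Pi=V+[0,\infty)\,a=V+[0,\infty)\,e$$
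of $V+\R a$. Its boundary is $V$. It has two properties.
\begin{enumerate}
\item[(i)] If $z\in\Pi$ and $\rho>0$, then $z+\rho e\in\Pi\setminus V$.
\item[(ii)] Let $z(t)=(t,x(t))$ be a curve along which $Y$ is constant, with $z(t_1)\in\Pi$. Then, for $t>t_1$, we have $z(t)=z(t_1)+(t-t_1)a\in\Pi\setminus V$.
\end{enumerate}
The first is clear. The second holds because $Y(u+sa)=Y(u)+sY(a)=Y(u)$ for $u\in V$ and $s\geq0$, and because $Y(t,\cdot)$ is injective.

Let $\tau\in(0,1)$ be small, and let $\sigma(t)=\tau^2\lfloor t/\tau\rfloor$. For large $j$, choose a smooth non-decreasing function $\sigma_j$ equal to $\sigma$ outside the $1/j$-neighbourhood of $\tau\Z$. Define
$$G_j'(t,x)=G_j\big(t,\,x+\sigma_j(t)\,e\big).$$
Below, the constants implied in $O(\cdot)$ depend only on the system, on $e$ and on $A$. On $A$ we have $\sigma_j=O(\tau)$. So $G_j'$ is defined near $A$, its vector field is bounded by $\Lambda$ on $A$, and $|G_j'-H|\leq1/j+O(\tau)$ on $A$.

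Let $t\mapsto(t,x(t))$ be a uniform limit of orbits of $G_j'$ in $A$, with $j\to\infty$, defined on a compact interval. We claim that $Y$ varies by $O(\tau)$ along it. Set
$$z(t)=\big(t,\,x(t)+\sigma(t)\,e\big).$$
This curve is Lipschitz on each interval $I_k=[k\tau,(k+1)\tau)$ of its domain, and it jumps by $\tau^2e$ between consecutive intervals. On compact subsets of the interior of $I_k$ it is a limit of orbits of $G_j$. By $(**)$, $Y(z(t))$ is locally constant on $\{t\in I_k\mid z(t)\notin V\}$.

We show that $z$ meets $V$ during at most one of the intervals $I_k$. Let $t_0$ be the first time at which $z(t_0)\in V$, and let $I_k$ contain $t_0$. For $t\in I_k$ with $t\geq t_0$, apply (ii) from the last time in $[t_0,t]$ at which $z$ lies in $V$. This shows that $z(t)\in\Pi$. Since $\Pi$ is closed, (i) gives $z((k+1)\tau)\in\Pi\setminus V$. By (ii), the curve then moves in the direction $a$ and stays in $\Pi\setminus V$ throughout $I_{k+1}$. By (i) and (ii), the same holds on all later intervals.

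So $Y(z(t))$ is constant on every $I_k$ except possibly one, on which it varies by $O(\tau)$. There are $O(1/\tau)$ jumps, and each changes $Y(z(t))$ by $O(\tau^2)$, because $Y$ is Lipschitz. Finally $Y(t,x(t))-Y(z(t))=O(\tau)$. This proves the claim.

By the Arzel\`a--Ascoli theorem, for $j$ large enough, $Y$ varies by $O(\tau)$ along every orbit of $G_j'$ in $A$. Thus $G_j'$ is an $(\eps,\Lambda)$-approximation on $A$ if we take $\tau$ small and then $j$ large.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop main}]
A spine has codimension at most $2n+1$. By Lemma \ref{lemma tangent} and Proposition \ref{prop conical}, all tangent systems are $(\Lambda_H+4n+3)$-approximable. We conclude by Lemma \ref{lemma gluing} with $E=A$.
\end{proof}

\subsection{Approximation of embeddings and isotopies}

\begin{proof}[Proof of Theorem \ref{theo embedding}]
On a compact set, an affine symplectic map agrees with a compactly supported Hamiltonian diffeomorphism. After composing with translations, we may therefore assume that $0\in U$, that $\phi(0)=0$, and that $\phi$ is differentiable at $0$ with symplectic differential $D$.

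Let $K\subset U$ be compact. Choose $\rho>0$ and a compact convex set $K^+\subset U$ which contains $0$ and the closed $\rho$-neighbourhood of $K$. The map $\phi$ is $L$-bilipschitz on $K^+$ for some $L$. For $s\geq1$ we have $K^+/s\subset K^+$, so $\phi_s(y)=s\phi(y/s)$ is also $L$-bilipschitz on $K^+$. As $s\to\infty$, it converges to $D$ uniformly on $K^+$.

Let $0<\eps<\rho/2$. Fix $s_0>1$ such that $|\phi_{s_0}-D|<\eps/L$ on $K^+$. Let $y\in K$. By invariance of domain, the image under $\phi_{s_0}$ of the ball of radius $\eps$ about $y$ contains the ball of radius $\eps/L$ about $\phi_{s_0}(y)$. Hence $Dy=\phi_{s_0}(y')$ with $|y'-y|<\eps$.

Consider the system $(Y,H)$ of Lemma \ref{lemma liouville}, restricted to a relatively compact neighbourhood of
$$A=\{(s,\phi_s(y))\mid1\leq s\leq s_0,\ y\in K^+\}.$$
Proposition \ref{prop main} gives an approximation $G$ on $A$ with error $\eps$. We cut it off away from $A$ so that it has compact support. Follow the orbit of $G$ through $(s_0,Dy)$ backwards in time. As long as it stays in $A$, the value of $Y$ stays within $2\eps$ of $y$, hence away from the boundary of $K^+$. So the orbit stays in $A$ until $s=1$. It arrives at a point $\phi(y'')$ with $|y''-y|\leq2\eps$.

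The composition of $D$ with the flow of $G$ from time $s_0$ to time $1$ is therefore $2L\eps$-close to $\phi$ on $K$. Since $K$ and $\eps$ are arbitrary, the theorem follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{theo isotopy}]
Let $K\subset M$ be a compact neighbourhood of a compact set containing the supports of all the $H_t$ and $\phi_t$. Let $\eps>0$ be small. Proposition \ref{prop main} gives an $(\eps,\Lambda)$-approximation $G$ on $[\eps,1-\eps]\times K$, with $\Lambda$ independent of $\eps$. It vanishes near the boundary of $K$, and we extend it by zero.

Choose a smooth non-decreasing map $\beta:[0,1]\to[\eps,1-\eps]$ which is the identity on $[2\eps,1-2\eps]$, and set $G'(t,x)=G(\beta(t),x)$. Then $|G'-H|=O(\eps)$. Along an orbit of $G'$, the Lipschitz map $Y$ varies by at most $\eps$ during $[2\eps,1-2\eps]$, and by $O(\eps)$ during the remaining time. Since $Y(0,x)=x$, we get $d(\phi_t^{-1}\phi_{G'}^t(x),x)=O(\eps)$, and so $d(\phi_{G'}^t(x),\phi_t(x))=O(\eps)$, uniformly in $t$ and $x$.
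\end{proof}

\subsection{Proof of the corollaries}

\begin{proof}[Proof of Corollary \ref{corol squeezing}]
Smooth and piecewise linear maps are tame. A tame symplectic embedding of a convex neighbourhood of $K$ into $W$ is approximated near $K$ by Hamiltonian diffeomorphisms, by Theorem \ref{theo embedding}. These are approximated in turn by piecewise linear symplectic homeomorphisms, by Proposition \ref{prop PL} below. Close enough approximations still map a neighbourhood of $K$ into $W$. The last assertion follows from Gromov's theorem \cite{gromov}, applied to closed balls of radius less than $r$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{corol arnold}]
We use two known facts about the spectral invariants $c(\alpha,G)$, where $\alpha$ is a non-zero homology class of $M$. First, $c(\alpha,G)$ is $1$-Lipschitz in $G$ for the uniform norm, and for smooth $G$ it is the action of a contractible $1$-periodic orbit \cite{schwarz}. Second, Buhovsky, Humili\`ere and Seyfaddini \cite{bhs2} proved that the differences $c(\alpha,G)-c(\alpha',G)$ extend continuously to homeomorphisms which are $C^0$-limits of Hamiltonian diffeomorphisms. They also proved that if such a homeomorphism has fewer than $\cl(M)$ distinct spectral invariants, then it has infinitely many fixed points.

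Let $G_j$ be given by Theorem \ref{theo isotopy}. Up to a common constant, the spectral invariants of $\phi_1$ are the numbers $c(\alpha,H)=\lim c(\alpha,G_j)$. If there are fewer than $\cl(M)$ of them, we are done.

In any case, choose a contractible periodic orbit of $G_j$ with action $c(\alpha,G_j)$. A subsequence of these loops converges uniformly to a contractible loop $t\mapsto\phi_t(p)$, where $p$ is a fixed point of $\phi_1$. The loops are uniformly Lipschitz, so the symplectic areas they bound converge. Hence $c(\alpha,H)$ is the action of the orbit of $p$. Distinct spectral invariants thus come from distinct fixed points.
\end{proof}

\begin{proof}[Proof of Corollary \ref{corol calabi}]
Let $\phi$ be such a homeomorphism. The function $S$ in (\ref{eq action}) can be chosen with compact support. Set $\phi_0=\Id$. The maps $s\phi(x/s)$, $s\phi^{-1}(x/s)$ and $2sS(x/s)$ have bounded derivatives on $(0,1]\times\RN$. By Lemma \ref{lemma liouville}, $(\phi_s)_{s\in[0,1]}$ is a tame Hamiltonian isotopy from $\Id$ to $\phi$. By Theorem \ref{theo isotopy}, $\phi$ is a hameomorphism.

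Similarly $[\mu_t,\phi]=\phi_{e^{t/2}}\circ\phi^{-1}$ is a tame Hamiltonian isotopy, generated by $e^tS(e^{-t/2}x)$. It is therefore a $C^0$-Hamiltonian isotopy, and $\phi\in G_3$.
\end{proof}

\begin{remark}
The extension of the Calabi homomorphism constructed in \cite{humi} takes the value $\frac1{n+1}\int S\,\omega^n$ at $\phi$. This equals the integral over $[0,1]\times\RN$ of the Hamiltonian $2sS(x/s)$. It is therefore the limit of the Calabi invariants of the diffeomorphisms $\phi^1_{G_j}$ that Theorem \ref{theo isotopy} provides for the isotopy $(\phi_s)$.
\end{remark}

\section{Examples in $\RN$}

\subsection{Piecewise linear maps}

For $v\in\RN$ and a locally Lipschitz function $g:\R\to\R$, the \emph{shear}
$$x\mapsto x+g(\omega(v,x))\,v$$
is a symplectic homeomorphism. It is piecewise linear when $g$ is. Shears give the converse of Theorem \ref{theo embedding} used above. We make no claim of novelty for it: approximation by piecewise linear symplectic maps goes back to \cite{gratza}, and approximation by products of shears appears for instance in \cite{turaev}.

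\begin{prop}\label{prop PL}
Every smooth compactly supported Hamiltonian diffeomorphism of $\RN$ is a limit, uniformly on compact sets, of piecewise linear symplectic homeomorphisms of $\RN$.
\end{prop}

\begin{proof}
The set of such limits is closed, and it is stable under composition. By discretizing time, it suffices to treat the flow of an autonomous Hamiltonian. Approximate this Hamiltonian by a polynomial, in the $C^2$ norm on a large ball. A polynomial is a linear combination of powers $\omega(v,\cdot)^k$ of linear forms, and the flow of each term consists of shears. By the Lie--Trotter formula, the given flow is approximated on a smaller ball by products of such shears. In each factor, approximate $g$ by a piecewise linear function.
\end{proof}

Together with Theorem \ref{theo embedding}, this shows that the smooth and the piecewise linear symplectic homeomorphisms of $\RN$ have the same closure for uniform convergence on compact sets.

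\subsection{Cones}

\begin{example}
A contactomorphism of the standard sphere $S^{2n-1}$ which preserves the coorientation lifts to a homogeneous symplectic diffeomorphism of $\RN\setminus\{0\}$. This lift extends to a bilipschitz homeomorphism of $\RN$. The extension is tame, since it is smooth away from $0$ and is its own tangent map at $0$. By Theorem \ref{theo embedding} it is a limit of Hamiltonian diffeomorphisms, whether or not the contactomorphism is isotopic to the identity.
\end{example}

The next example shows that the trapping dealt with in Section \ref{section conical} really occurs.

\begin{example}\label{example trap}
Let $P(\theta)$ be a smooth $2\pi$-periodic function with exactly two zeros, affine with non-zero slope near each of them, and such that $\int_0^{2\pi} P(\theta)e^{i\theta}d\theta=0$. One obtains such a function by subtracting from $1$ a narrow even bump of height $2$ centred at $0$ and a low even bump centred at $\pi$.

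On each of the two arcs where $P\neq0$, set $Q=P\int P^{-2}$. At a zero where $P$ has slope $c$, both one-sided limits of $Q$ equal $-1/c$. So $Q$ is continuous and piecewise smooth, and $PQ'-QP'=1$. The curve $(P,Q)$ turns monotonically around the origin, and does so exactly once. Hence, in polar coordinates,
$$\psi(r,\theta)=\big(rP(\theta),\,rQ(\theta)\big)$$
is a tame symplectic homeomorphism of $\R^2$.

The function $H=rP(\theta)$ generates the conjugate by $\psi$ of a translation flow, which has no fixed point. However, the gradient of $H$ has mean zero on every circle centred at the origin. So the origin is fixed by the flow of every mollification of $H$ with a radial kernel.
\end{example}

Finally, injectivity cannot be dropped from Theorem \ref{theo embedding}, even if one only asks for approximation by immersions.

\begin{example}
The map $b(r,\theta)=(r/\sqrt2,\,2\theta)$, written in polar coordinates, is Lipschitz and semialgebraic, and it satisfies $b^*\omega=\omega$ away from $0$. Suppose that an immersion is uniformly close to $b$ on the closed unit disk. Then it restricts to a covering over the disk of radius $1/2$, and so it has a continuous section $q$ over that disk. On the circle of radius $1/4$, the map $b\circ q$ is close to the identity, yet its winding number about $0$ is even. This is a contradiction.
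\end{example}

\end{document}
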